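# Generalized gamma convolutions in several variables: matrix products, polymers and Liouville measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We introduce a class of random vectors whose one-dimensional members form Thorin's class, and prove that it is stable under multiplication by matrices whose entries are independent generalized gamma convolutions (GGC). The scalar case answers a question of Bondesson and implies both his product theorem and his power conjecture. The matrix case shows that every directed polymer partition function with independent GGC weights is GGC, hence self-decomposable. The same holds for the stochastic heat equation, the critical two-dimensional stochastic heat flow and, by a companion theorem, the Liouville measure. As an application, the masses of the stochastic heat flow have negative moments of all orders.

## 1. Introduction

Let $\Gamma_\theta$ be a gamma variable of shape $\theta$. A *GGC* is a limit in law of finite sums $\sum a_k\Gamma_{\theta_k}$ with independent terms and $a_k\ge0$. Allowing real $a_k$ gives *Thorin's class*, whose nonnegative members are the GGC [B92]. These laws are self-decomposable. They are therefore infinitely divisible and, unless degenerate, have unimodal densities [Sa].

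A positive function on $(0,\infty)$ is *HCM* if it is a pointwise limit of finite products $Cz^b\prod(z+t_k)^{-\delta_k}$ with $b\in\mathbb R$ and $C,t_k,\delta_k>0$.

### Previous results

Thorin [T] proved that the lognormal law is GGC, and Bondesson [B92] that every HCM density is. Bosch and Simon [BS13] showed that Fréchet laws are self-decomposable by writing them as exponential functionals, and later that they are GGC [BS15]. The strongest general closure results known are the following.

* The product of two independent GGC is GGC (Bondesson [B15]).
* Bondesson [B15, §9] asked for a version for Thorin's class on $\mathbb R$. Kloster [K] proved one for multipliers with an HCM density.
* Bondesson conjectured that $Y^q$ is GGC whenever $Y$ is GGC and $q\ge1$. Proofs have been proposed in preprints by Sjödin [Sj26] and by Wang and Yin [WY].

These results combine *independent* variables. They cover exponential functionals along a single path, but not sums over a lattice of overlapping paths, nor exponential functionals of planar fields. Yet the Fréchet law of [BS13] is itself the law of the total mass of a multiplicative chaos on the circle [R]. This suggests that infinite divisibility holds much more widely.

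### New results

Let $\mathbb H$ be the open upper half-plane. Let $\mathcal P_n$ be the set of holomorphic functions on $\mathbb H^n$ with nonnegative imaginary part. Let $\mathcal A_n$ be the set of zero-free holomorphic $F$ on $\mathbb H^n$ such that $\partial_jF/F\in\mathcal P_n$ for all $j$.

**Definition.** A random vector $Z\in\mathbb R^n$ belongs to $\mathcal T_n$ if there is $F\in\mathcal A_n$ with $F(z)=\mathbb Ee^{-z\cdot Z}$ for all $z\in i(0,\infty)^n$.

We show in Lemma 9 that $\mathcal T_1$ is Thorin's class. If $Z\in\mathcal T_n$ is nonnegative, then $a\cdot Z$ is GGC for every $a\in[0,\infty)^n$. We make no claim of joint infinite divisibility.

**Theorem 1.** *Let $Z\in\mathcal T_n$. Let $M$ be an $m\times n$ matrix, independent of $Z$, with independent GGC entries. Then $MZ\in\mathcal T_m$.*

**Corollary 2.**

(a) *If $X$ is in Thorin's class and $Y$ is an independent GGC, then $XY$ is in Thorin's class.*

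(b) *Put independent GGC weights on the edges and vertices of a finite acyclic directed graph. For any two vertices, the sum over directed paths between them of the product of the weights along the path is GGC.*

(c) *If $Y$ is GGC and $q\ge1$, then $Y^q$ is GGC.*

Part (a) answers Bondesson's question. Taking $X=1$ shows that no larger class of nonnegative multipliers is possible. Part (b) covers polymers in every dimension and at every temperature, with lognormal, inverse gamma or Fréchet weights for example. For (c) only the proof is new.

Next comes a several-variable form of the theorem that HCM densities are GGC.

**Theorem 3.** *A random vector with a density on $(0,\infty)^n$ of either of the following forms belongs to $\mathcal T_n$.*

(a) *$\Psi(z)\prod z_j^{a_j-1}$, where $a_j>0$, the function $\Psi\in\mathcal A_n$ extends continuously to $\mathbb H^n\cup(0,\infty)^n$, and on $(0,\infty)^n$ it is positive and nonincreasing in each variable.*

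(b) *$\prod_jf_j(z_j)\prod_{j<k}f_{jk}(z_j/z_k)$, where all factors are HCM.*

The densities in (b) are multivariate HCM in the sense of Bondesson and Sjödin [B09, Sj15], who studied them and their Laplace transforms by real-variable methods. We claim no priority for the scalar consequence of (b). The new point there is membership in $\mathcal T_n$.

**Theorem 4.** *Let $G$ be a Gaussian vector with invertible covariance matrix $Q^{-1}$. Then $(e^{G_1},\dots,e^{G_n})\in\mathcal T_n$ if and only if $Q$ has nonpositive off-diagonal entries and nonnegative row sums, that is, $G$ is a discrete Gaussian free field.*

**Theorem 5.** *The following variables are GGC.*

(a) *$\int f\,d\mu_\gamma$, where $\mu_\gamma$, $0<\gamma<2$, is the Liouville measure of the Dirichlet free field in a bounded planar domain, $f\ge0$ is Borel, and the integral is a.s. finite.*

(b) *The solution $u(t,x)$ of the one-dimensional stochastic heat equation with multiplicative space-time white noise and $u(0,\cdot)=\delta_0$.*

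(c) *$\mathscr Z_t^\vartheta(f,g)=\iint f(x)g(y)\,\mathscr Z^\vartheta_{0,t}(dx,dy)$, where $\mathscr Z^\vartheta$ is the critical two-dimensional stochastic heat flow of [CSZ] and $f,g\in C_c(\mathbb R^2)$ are nonnegative.*

To our knowledge, even infinite divisibility had not been established in these cases.

For the heat flow, strict positivity is due to Clark and Tsai [CT] and Nakashima [N]. The best lower tail bound we know is Nakashima's: the mass between two balls is less than $e^{-x}$ with probability at most $\exp(-x^{2/3-o(1)})$. This does not give any negative moment.

**Theorem 6.** *Let $\vartheta\in\mathbb R$ and $t>0$, and let $f,g\in C_c(\mathbb R^2)$ be nonnegative and nonzero. There is $c>0$ such that, for all large $x$,*
$$\mathbb P\big(\mathscr Z_t^\vartheta(f,g)<e^{-x}\big)\le\exp\big(-cx^2/(\log x)^4\big).$$
*In particular, all negative moments are finite.*

The class $\mathcal A_n$ contains the negative powers of polynomials with no zero in $\mathbb H^n$. Our approach is inspired by the theory of operators preserving such polynomials [LS, BB], but uses no result from it.

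## 2. The analytic core

Nevanlinna's representation of $Y\in\mathcal P_1$ gives
$$|Y(z)|\le3|Y(i)|\,\frac{1+|z|^2}{\operatorname{Im}z}.\tag{1}$$
Applying this in each variable after an affine change shows that a subset of $\mathcal P_n$ bounded at one point is locally bounded. Also, if $F\in\mathcal A_n$, then $|F|$ is nonincreasing in each $\operatorname{Im}z_j$.

The following lemma says that certain complex averages are genuine probability averages along curves of steepest descent.

**Lemma 7.** *Let $u$ be holomorphic and zero-free on $\mathbb H$, with $\operatorname{Im}(u'/u)\ge\delta>0$. Let $Y\in\mathcal P_1$ and $V(z)=\int_z^{z+i\infty}u(w)\,dw$. Then:*

(i) *$-u(z)^{-1}\int_z^{z+i\infty}Yu'\,dw$ belongs to $\mathcal P_1$;*

(ii) *$V$ is zero-free and $\operatorname{Im}(V'/V)\ge\delta$;*

(iii) *$V(z)^{-1}\int_z^{z+i\infty}Yu\,dw$ belongs to $\mathcal P_1$.*

*Proof.* We have $|u(w+iy)|\le e^{-\delta y}|u(w)|$, and (1) applies to $Y$ and to $u'/u$. Hence $W(w)=-\int_w^{w+i\infty}Yu'$ is holomorphic and $W'=Yu'$. For fixed $z$,
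$$|W(w)|\le C(1+|w|)^4|u(w)|\qquad\text{when }\operatorname{Im}w\ge\operatorname{Im}z.$$

The involution $\zeta\mapsto-1/\zeta$ exchanges $\{\operatorname{Im}\zeta\ge\delta\}$ with $\Delta\setminus\{0\}$, where $\Delta$ is the closed disc with diameter $[0,i/\delta]$. Solve
$$\gamma'(s)=-u(\gamma(s))/u'(\gamma(s)),\qquad\gamma(0)=z.$$
The velocity lies in $\Delta$, so it is bounded and points upward. The solution therefore exists in $\mathbb H$ for all $s\ge0$ and grows at most linearly. Moreover $u(\gamma(s))=e^{-s}u(z)$, so $W(\gamma(s))\to0$. Integrating the derivative of $W\circ\gamma$ gives
$$W(z)=u(z)\int_0^\infty Y(\gamma(s))\,e^{-s}\,ds.\tag{2}$$
This proves (i).

Taking $Y=-u/u'$ in (2) shows that $V/u$ lies in $\Delta$ and has positive imaginary part. Since $V'/V=-u/V$, this proves (ii). Finally, (iii) is (i) applied to $V$. ∎

Write points of $\mathbb H^n$ as $(z,x)$ with $z\in\mathbb H$. For $c\in\mathbb H$ and $\theta>0$ define, with principal branches,
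$$T_\theta K(z,c,x)=\frac{c^{-\theta}}{\Gamma(\theta)}\int_0^{i\infty}K(z+w,x)\,w^{\theta-1}e^{-w/c}\,dw.$$
If $K=YF$ with $F\in\mathcal A_n$ and $Y\in\mathcal P_n$, the integral converges locally uniformly on $\mathbb H^{n+1}$, by (1) and the monotonicity of $|F|$. For fixed $c$, the beta integral gives $T_\theta T_{\theta'}=T_{\theta+\theta'}$. For $c\in i(0,\infty)$,
$$T_\theta K(z,c,x)=\mathbb E\,K(z+c\Gamma_\theta,x).\tag{3}$$

**Proposition 8.** *Let $F\in\mathcal A_n$, $Y\in\mathcal P_n$ and $0<\theta\le1$. Then $T_\theta F\in\mathcal A_{n+1}$ and $T_\theta(YF)/T_\theta F\in\mathcal P_{n+1}$.*

*Proof.* Fix $z,c,x$, suppress $x$, and put $g=F'/F$. The function $u(w)=F(z+w)w^{\theta-1}e^{-w/c}$ satisfies
$$\operatorname{Im}\frac{u'(w)}{u(w)}=\operatorname{Im}\Big(g(z+w)-\frac{1-\theta}w-\frac1c\Big)\ge\operatorname{Im}\Big(-\frac1c\Big)>0.$$
By Lemma 7(ii), $|\int_{i\varepsilon}^{i\infty}u|$ is positive and increases as $\varepsilon\downarrow0$. Thus $T_\theta F\neq0$. Letting $\varepsilon\downarrow0$ in Lemma 7(iii) gives
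$$\operatorname{Im}\frac{T_\theta(YF)}{T_\theta F}\ge0.\tag{4}$$
Taking $Y=\partial_jF/F$ handles the logarithmic derivatives of $T_\theta F$ in $z$ and $x$.

For the derivative in $c$, note that
$$\partial_c\big(c^{-\theta}w^{\theta-1}e^{-w/c}\big)=-c^{-\theta-1}\partial_w\big(w^\theta e^{-w/c}\big).$$
Integration by parts gives $\partial_cT_\theta F=\theta T_{\theta+1}F'=\theta T_\theta(T_1F')$. By (4), it suffices to show that $T_1F'/F\in\mathcal P_1$ as a function of $z$.

Put $v(w)=F(w)e^{-w/c}$ and $R=g/(1-cg)$. The denominator does not vanish, since $\operatorname{Im}(1/c)<0$, and
$$\operatorname{Im}R=\frac{\operatorname{Im}g+|g|^2\operatorname{Im}c}{|1-cg|^2}\ge0.$$
Since $-Rv'=gv/c$, we have
$$\frac{T_1F'(z)}{F(z)}=-\frac1{v(z)}\int_z^{z+i\infty}Rv'\,dw.$$
Lemma 7(i) finishes the proof. ∎

## 3. Proofs of Theorem 1 and Corollary 2

We use the following classical facts [SSV, Chapters 6–8]. A nonnegative variable with Laplace transform $\varphi$ is GGC if and only if $-\varphi'/\varphi$ is a Stieltjes function $a+\int U(dt)/(s+t)$. A nonnegative analytic function $S$ on $(0,\infty)$ is Stieltjes if and only if $-S$ extends to a member of $\mathcal P_1$, and if and only if $sS(s)$ does.

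**Lemma 9.**

(i) *If $F_k\in\mathcal A_n$ and $F_k(z)\to\mathbb Ee^{-z\cdot Z}$ uniformly on bounded subsets of $i(0,\infty)^n$, then $Z\in\mathcal T_n$.*

(ii) *The classes $\mathcal T_n$ are stable under limits in law and under deterministic matrices with nonnegative entries.*

(iii) *$\mathcal T_1$ is Thorin's class.*

*Proof.* (i) Choose a bounded open box $B\subset(0,\infty)^n$ such that the limit is within $1/2$ of $1$ on $iB$, and fix $z_0\in iB$. For large $k$, choose holomorphic logarithms $h_k$ of $F_k$ that converge uniformly on $iB$. Put $m_k=1+\max_j|\partial_jh_k(z_0)|$. By (1), the functions $h_k/m_k$ are locally bounded.

If $m_k\to\infty$ along a subsequence, a further subsequence of $h_k/m_k$ has a limit that vanishes on $iB$, hence everywhere. But its gradient at $z_0$ is nonzero, a contradiction. So $(h_k)$ is locally bounded. If $h$ is a subsequential limit, then $e^h\in\mathcal A_n$ is the required function.

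(ii) Stability under limits follows from (i). If $A$ has positive entries, then $F(A^{\mathsf T}z)$ is the required function for $AZ$. Nonnegative entries follow by a limit.

(iii) Thorin's class consists of the laws with
$$\log\mathbb Ee^{-zX}=\alpha z+\frac{\beta z^2}2-\int\Big[\log\Big(1-\frac zt\Big)+\frac{zt}{1+t^2}\Big]U(dt),\qquad z\in i\mathbb R,$$
where $\alpha\in\mathbb R$, $\beta\ge0$, and $U$ is a positive measure with $\int\log(1+t^{-2})\,U(dt)<\infty$ [B92, Chapter 7]. The derivative of the right side is the Nevanlinna representation of a member of $\mathcal P_1$, so these laws are in $\mathcal T_1$.

Conversely, for a law in $\mathcal T_1$, write $F'/F$ in Nevanlinna form. Since $F(i0+)=1$, integrating its imaginary part from $0$ to $i$ gives
$$\beta+\int\log(1+t^{-2})\,U(dt)=-2\log|F(i)|<\infty.$$
Integrating $F'/F$ then gives the representation above. ∎

**Proof of Theorem 1.** Let $\theta\le1$ and let $\Gamma_\theta$ be independent of $Z$. By (3) and Proposition 8,
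$$(Z_1,\Gamma_\theta Z_1,Z_2,\dots,Z_n)\in\mathcal T_{n+1}.$$
We may therefore append any finite number of independent gamma multiples, of shapes at most $1$, of any of the coordinates. Nonnegative linear combinations of these give the theorem when each $M_{jk}$ is a finite sum of independent scaled gamma variables. Limits in law give the general case. ∎

**Proof of Corollary 2.** Part (a) is the case $m=n=1$.

For (b), turn vertex weights into edge weights by splitting vertices. Order the vertices reachable from the source $o$ so that edges go forward. The path sums satisfy $Z_o=1$ and $Z_v=\sum_{e=(u,v)}X_eZ_u$, where the weights $X_e$ entering $v$ are independent of the earlier path sums. Nonnegative constants are GGC, so appending $Z_v$ is an application of Theorem 1. By induction the whole vector $(Z_v)$ is in the class, and each coordinate is GGC.

For (c), by iteration we may assume $1<q\le2$. We may also assume $Y\not\equiv0$. Let $X$ be an independent stable variable with $\mathbb Ee^{-zX}=e^{z^q}$ for $\operatorname{Re}z\ge0$. Since $qz^{q-1}\in\mathcal P_1$, we have $X\in\mathcal T_1$. Hence $XY\in\mathcal T_1$, with some function $F\in\mathcal A_1$.

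Let $\varphi$ be the Laplace transform of $Y^q$. On $i(0,\infty)$ we have $F(z)=\varphi(s)$, where $s=e^{-i\pi}z^q$. This continues $\varphi$, without zeros, to the sector $-\pi<\arg s<(q-1)\pi$. There
$$C(s):=-\frac{s\varphi'(s)}{\varphi(s)}=-\frac zq\,\frac{F'(z)}{F(z)}.$$
So $C$ has a harmonic argument with values in $[\arg z-\pi,\arg z]$. This argument vanishes for $s>0$. Its limit values as $\arg s\downarrow-\pi$ lie in $[-\pi,0]$. By the maximum principle for bounded harmonic functions, it lies in $[-\pi,0]$ throughout the lower half-plane. By reflection, $C$ extends to a member of $\mathcal P_1$. Hence $Y^q$ is GGC. ∎

## 4. Densities and Gaussian vectors

**Proof of Theorem 3(a).** The two monotonicity properties of $\Psi$ give
$$|\Psi(w+\xi+i\eta)|\le\Psi(w+\xi)\le\Psi(w),\qquad w,\xi,\eta\in(0,\infty)^n.\tag{5}$$
Let $\zeta=\varepsilon(1+i)(1,\dots,1)$. For $x\in(-\mathbb H)^n$ put
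$$I_\varepsilon(x)=\int_{i(0,\infty)^n}\Psi(\zeta+w)\,e^{-x\cdot(\zeta+w)}\prod_jw_j^{a_j-1}dw_j.$$

For fixed $c$ and $\theta\le1$, Proposition 8 says that
$$(F,Y)\mapsto\big(T_\theta F,\;T_\theta(YF)/T_\theta F\big)$$
preserves $\mathcal A_n\times\mathcal P_n$. Start from $(\Psi,z_k)$. Apply this map repeatedly in each variable $j$, with $c=1/x_j$ and with shapes summing to $a_j$, and evaluate at $\zeta$. We find that $I_\varepsilon\ne0$ and $\operatorname{Im}(-\partial_kI_\varepsilon/I_\varepsilon)\ge0$. Hence $F_\varepsilon(z)=\overline{I_\varepsilon(\bar z)}$ belongs to $\mathcal A_n$.

When every $x_j$ lies in the open fourth quadrant, (5) allows us to rotate the contours to $(0,\infty)$. By (5) and continuity, the rotated formula remains valid for $x\in-i(0,\infty)^n$. Dominated convergence then gives $F_\varepsilon(z)\to\mathbb Ee^{-z\cdot Z}$ as $\varepsilon\downarrow0$, uniformly on bounded subsets of $i(0,\infty)^n$. Apply Lemma 9(i). ∎

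**Proof of Theorem 3(b).** The density is a pointwise limit of functions
$$p_k(z)=C\prod_jz_j^{b_j}\prod_r\ell_r(z)^{-\delta_r},$$
where $\delta_r>0$ and the $\ell_r$ are nonzero affine forms with nonnegative coefficients. Each $\ell_r^{-\delta_r}$ is in $\mathcal A_n$. After moving negative powers of the $z_j$ into $\Psi$, part (a) applies to the normalization of $p_k$ whenever $p_k$ is integrable.

In the coordinates $y_j=\log z_j$, the measures $p_k(z)\,dz$ become $e^{-V_k(y)}dy$ with $V_k$ convex. Thus $V_k\to V$ locally uniformly, where $V$ is convex and $e^{-V}$ is integrable. Choose $R$ such that $V\ge V(0)+2$ on $\{|y|=R\}$. For large $k$, convexity gives $V_k(y)\ge V_k(0)+|y|/R$ when $|y|\ge R$. So the convergence holds in $L^1$, and Lemma 9(ii) applies. ∎

**Proof of Theorem 4.** *Sufficiency.* The identity
$$(\log z)^2=2\int_1^\infty\log\frac{(z+t)(z^{-1}+t)}{(1+t)^2}\,\frac{dt}t,$$
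which is checked by differentiation, shows that $e^{-c(\log z)^2}$ is HCM for $c\ge0$. If $\kappa_j$ are the row sums of $Q$, then
$$y^{\mathsf T}Qy=\sum_j\kappa_jy_j^2-\sum_{j<k}Q_{jk}(y_j-y_k)^2.$$
So Theorem 3(b) applies.

*Necessity.* We may take $G$ centred and $n\ge2$. Put $Z_j=e^{G_j}$ and suppose $Z\in\mathcal T_n$. By Schwarz reflection in one variable at a time, its function $F$ equals its Laplace transform when all variables lie in the first quadrant. Fix $k$ and put
$$m(x)=\mathbb E[Z_ke^{-x\cdot Z}]\big/\mathbb Ee^{-x\cdot Z}.$$
Then $-m$ extends to a member of $\mathcal P_n$. Consequently $m$ is nonincreasing in each coordinate. Also $s\mapsto m(sx)$ is Stieltjes, so $s\,m(sx)$ is nondecreasing. By continuity, both monotonicity properties hold on $[0,\infty)^n$.

Let $G'=(G_j)_{j\ne k}$ have covariance $\Sigma$, and put $\mu=\Sigma\mathbf 1$. We have $\mathbb E[Z_k\mid G']=Ce^{w\cdot G'}$ with $w_j=-Q_{kj}/Q_{kk}$. Take $x_k=0$ and $x_j=\lambda\xi_je^{\lambda\mu_j}$ with $\xi_j>0$. Under the weight $e^{-x\cdot Z}$, the vector $y=G'+\lambda\mu$ has density proportional to
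$$\exp\Big(-\tfrac12y^{\mathsf T}\Sigma^{-1}y+\lambda\sum_{j\ne k}(y_j-\xi_je^{y_j})\Big).$$
Laplace's method gives $e^{\lambda w\cdot\mu}m(x)\to C\prod\xi_j^{-w_j}$ as $\lambda\to\infty$. The two monotonicity properties force $w_j\ge0$ and $\sum w_j\le1$. These are the stated conditions on row $k$. ∎

**Remark.** Positive correlation does not suffice even for infinite divisibility. Let $N$ be standard normal. The Laplace transform of $e^N+e^{kN}$ tends to $\mathbb E[\exp(-se^N);N<0]$ as $k\to\infty$. If infinitely many of these sums were infinitely divisible, so would be the bounded nonconstant variable $e^N$ conditioned on $N<0$. That is impossible.

## 5. Proof of Theorem 5

**(a)** Let $D$ be the domain. Normalize the free field $h$ so that its Cameron–Martin space is $H=H_0^1(D)$ with squared norm $\frac1{2\pi}\int|\nabla\xi|^2$. Normalize $\mu_\gamma$ to have mean Lebesgue measure. Other normalizations only change $f$.

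We use Shamov's approximation theorem [Sh, Theorem 3]. Suppose that bounded operators $A_k:H\to L^2(D)$ converge strongly to the inclusion $\iota$, that the covariance kernels of $A_kh$ converge in measure to that of $h$, and that the total masses of the normalized chaos measures $\mu^{(k)}$ of $\gamma A_kh$ are uniformly integrable. Then $\int f\,d\mu^{(k)}\to\int f\,d\mu_\gamma$ in $L^1$ for every $f\in L^1(D)$.

Following [She], triangulate $2^{-k}\mathbb Z^2$ by diagonals of slope one. Let $\Pi_k$ be the orthogonal projection of $H$ onto the continuous piecewise affine functions with compact support in $D$. Their Dirichlet integral equals the nearest-neighbour discrete energy. So the vertex values of $\Pi_kh$ form a discrete free field with zero boundary values.

Let $A_k\xi$ equal, on each lattice square, the value of $\Pi_k\xi$ at the lower left corner. Then $\|A_k-\iota\Pi_k\|\le C2^{-k}$, and $\Pi_k\to I$ strongly. Hence $A_k\to\iota$ and $A_k^*\to\iota^*$ strongly, so the covariance kernels $K_k$ converge weakly.

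The standard estimate for the lattice Green function gives
$$0\le K_k(x,y)\le-\log(|x-y|\vee2^{-k})+C.$$
Away from the diagonal and the boundary, these kernels are bounded and discrete harmonic in each variable. The discrete gradient estimate therefore upgrades weak convergence to locally uniform convergence there.

The same bound and Kahane's convexity inequality compare $\mu^{(k)}(D)$ with the chaos of a mollified log-correlated field plus an independent constant Gaussian field. This bounds $\mu^{(k)}(D)$ in $L^p$ for $1<p<4/\gamma^2$ [RV, §2]. Shamov's hypotheses thus hold.

For bounded $f\ge0$, the variable $\int f\,d\mu^{(k)}$ is a nonnegative constant plus a nonnegative combination of exponentials of a discrete free field. It is GGC by Theorem 4, and so is its limit. General $f$ follow by monotone convergence.

**(b)** The variable $u(t,x)$ is a limit in law of rescaled point-to-point partition functions of the $(1+1)$-dimensional polymer with independent Gaussian disorder [AKQ]. Apply Corollary 2(b).

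**(c)** Let $S$ be simple random walk on $\mathbb Z^2$, with expectation $\mathbf E_x$ when started at $x$. Let $\omega(n,y)$ be independent standard normal variables, and put
$$H_N=\sum_{n=1}^{N-1}\big(\beta_N\omega(n,S_n)-\beta_N^2/2\big),\qquad\sigma^2=e^{\beta_N^2}-1=\frac{1+\vartheta/\log N}{\sum_{n=1}^N\mathbf P_0(S_{2n}=0)}.$$
Caravenna, Sun and Zygouras [CSZ, Theorem 1.1] prove that, as $N\to\infty$ through even integers,
$$Z_N:=\frac1N\sum_{x\in\mathbb Z^2_{\rm even}}f_N(x)\,\mathbf E_x\big[e^{H_N}g_N(S_N)\big]\longrightarrow\mathscr Z_1^\vartheta(f,g)\quad\text{in law}.\tag{6}$$
Here $f_N$ and $g_N$ are the averages of $f(\cdot/\sqrt N)$ and $g(\cdot/\sqrt N)$ over the cells of the even lattice. Other times $t$ reduce to $t=1$ by scaling, with $\vartheta$ replaced by $\vartheta+\log t$ [CSZ, Theorem 1.2]. After adding a source and a sink, Corollary 2(b) shows that $Z_N$ is GGC. ∎

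## 6. Proof of Theorem 6

For a GGC, two moments control the entire lower tail.

**Lemma 10.** *If $W$ is GGC with mean $m>0$ and variance at most $vm^2$, where $v>0$, then $\mathbb Ee^{-sW}\le(1+smv)^{-1/v}$ for $s\ge0$.*

*Proof.* Write $-\varphi'(s)/\varphi(s)=\int_{[0,\infty)}(1+sr)^{-1}\nu(dr)$. The measure $\nu$ has mass $m$ and first moment $\operatorname{Var}W$. Jensen's inequality gives $-\varphi'/\varphi\ge m/(1+smv)$. Integrate in $s$. ∎

We apply this to polymers confined to disjoint tubes. The use of disjoint tubes with a change of drift is due to Nakashima [N]. He bounds each tube by the Paley–Zygmund inequality, where we can use Lemma 10.

Take $t=1$. Apply the map $(x_1,x_2)\mapsto(x_1+x_2,x_1-x_2)$ in (6). The walk then starts in $(2\mathbb Z)^2$ and has independent $\pm1$ coordinates. Let $|\cdot|$ be the supremum norm. Choose $a,b\in\mathbb R^2$ and $\rho>0$ such that $f$ and $g$ are bounded away from zero within distance $4\rho$ of $a$ and $b$ respectively.

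Let $K$ be a large integer and $L=\log K$. Constants $c,C$ do not depend on $K$ or $N$, and all estimates hold for even $N\ge N_0(K)$.

**Step 1: tubes.** For $k,l\in\{1,\dots,K\}^2$ put
$$r(t)=\sqrt{1+LK^2\min(t,1-t)},\qquad\gamma_k(t)=(1-t)a+tb+\rho\,r(t)\,k/K,$$
$$A_{kl}=\Big\{\Big|\frac{S_n}{\sqrt N}-\gamma_k(t)-\frac{t\rho l}K\Big|<\frac{\rho\,r(t)}{2K}\ \text{ for all }t=\frac nN\in[0,1]\Big\}.$$
For fixed $l$, the $K^2$ tubes are disjoint. For fixed $k$, their sections at time $N$ are disjoint. All tubes start within distance $3\rho\sqrt N$ of $a\sqrt N$ and end within the same distance of $b\sqrt N$.

Define a law $\mathbf P^k$ as follows. The point $S_0$ is uniform among the points of $(2\mathbb Z)^2$ within distance $\rho\sqrt N/(8K)$ of $\sqrt N\gamma_k(0)$. The steps $\Delta S_n$ are independent, with independent $\pm1$ coordinates and means
$$d_n=\sqrt N\big(\gamma_k(n/N)-\gamma_k((n-1)/N)\big),\qquad d:=\max_n|d_n|\le CLK^2/\sqrt N.$$
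Put $W_{kl}=\mathbf E^k[e^{H_N};A_{kl}]$. These variables are GGC by Corollary 2(b). For fixed $l$ they are independent.

The density of the steps with respect to simple random walk is
$$\prod_{n,j}(1+d_{n,j}\Delta S_{n,j})\le\exp\Big(\sum_nd_n\cdot\Delta S_n\Big).$$
Write $M_n=S_n-\sqrt N\gamma_k(n/N)$, so that $\Delta S_n=d_n+\Delta M_n$. We have
$$\sum_nd_n\cdot d_n\le C+C\int_0^1r'(t)^2dt\le CK^2L^2.$$
On $A_{kl}$ we have $|M_n|\le C\sqrt{NL}$. Since $r$ is concave, each coordinate of $d_n$ is monotone in $n$. Summation by parts gives $|\sum d_n\cdot\Delta M_n|\le CK^2L^{3/2}$. Each $\mathbf P^k$ has at least $cN/K^2$ starting points. Hence, for every $l$,
$$Z_N\ge e^{-C_0K^2L^2}\sum_kW_{kl}.\tag{7}$$

**Step 2: first moment.** Under $\mathbf P^k$, the interpolated process $M_{Nt}/\sqrt N$ converges in law to $\xi+B_t$. Here $|\xi|\le\rho/(8K)$ and $B$ is planar Brownian motion. The limiting tube condition follows from the two independent events
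$$|B_1-\rho l/K|<\frac\rho{8K},\qquad|B_t-tB_1|<\frac{\rho\,r(t)}{4K}\ \text{ for all }t\in[0,1].$$
The first has probability at least $cK^{-2}$.

For the second, let $\tau=2^j/(LK^2)\le1/2$ with $j\ge0$. The bridge reaches $(\rho/4)\sqrt{L\tau}$ on $[0,2\tau]$ with probability at most $Ce^{-cL}$. There are $O(L)$ such scales. By time reversal, the second event fails with probability $O(Le^{-cL})\le1/2$. Therefore
$$\mathbb EW_{kl}=\mathbf P^k(A_{kl})\ge cK^{-2}.\tag{8}$$

**Step 3: second moment.** Let $D_n$ be the difference of two independent walks with law $\mathbf P^k$. Disjointness of the terminal sections gives
$$\sum_l\mathbb EW_{kl}^2\le\mathbf E\Big[\prod_{n=1}^{N-1}\big(1+\sigma^2\mathbf 1_{\{D_n=0\}}\big);\ |D_N|\le\rho\sqrt N/K\Big].\tag{9}$$
By Fourier inversion, every $n$-step transition probability of $D$ is at most
$$u_n:=\Big(\frac1{2\pi}\int_{-\pi}^\pi\big(1-(1-d^2)\sin^2\xi\big)^nd\xi\Big)^2=\frac1{\pi(1-d^2)n}+O(n^{-2}),$$
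uniformly for $d\le1/2$. Put $q_n=\min(1/n,K^2/N)$ for $n\ge1$, and $q_0=u_0=0$. Then
$$\mathbf P(D_n=0)\le Cq_n,\qquad\mathbf P\big(|D_N|\le\rho\sqrt N/K\ \big|\ D_n=0\big)\le CNK^{-2}q_{N-n}.$$
Expanding the product bounds (9) by
$$CK^{-2}+CNK^{-2}(q*U*q)_N,\qquad U=\sum_{j\ge0}\sigma^{2j+2}u^{*j}.$$

We have $\sigma^{-2}=\pi^{-1}\log N+O(1)$. For fixed $\lambda>0$ and large $N$,
$$\sum_ne^{-\lambda n/N}u_n\le\pi^{-1}\log(N/\lambda)+C,$$
with $C$ independent of $\lambda$, because $d^2\log N\to0$. Fix $\lambda=\lambda(\vartheta)$ so large that this sum is at most $\sigma^{-2}-1$. Summing the geometric series gives $\sum_{n\le N}U_n\le e^\lambda$.

Differentiating the generating function of $U$ gives $nU_n=(U*U*\tilde u)_n$, where $\tilde u_n=nu_n\le C$. Hence $nU_n\le C$ for $n\le N$. Also $nq_n\le1$ and $\sum_{n\le N}q_n\le CL$. It follows that
$$N(q*U*q)_N=\sum_{n_1+n_2+n_3=N}(n_1+n_2+n_3)\,q_{n_1}U_{n_2}q_{n_3}\le CL^2.$$
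So $\sum_l\mathbb EW_{kl}^2\le CK^{-2}L^2$ for every $k$.

**Step 4: conclusion.** By averaging, there is an $l$ such that $\mathbb EW_{kl}^2\le CK^{-4}L^2$ for at least $K^2/2$ values of $k$. By (8), Lemma 10 applies to these variables with $m\ge cK^{-2}$ and $v=CL^2\ge1$. Independence gives
$$\mathbb E\exp\Big(-s\sum_kW_{kl}\Big)\le(1+csK^{-2})^{-cK^2/L^2}.$$

Given large $x$, let $K$ be the largest integer with $C_0K^2L^2\le x/2$. Then $K^2\asymp x/(\log x)^2$ and $L\asymp\log x$. Take $s=e^{x/2}$. By (7) and Markov's inequality,
$$\mathbb P(Z_N<e^{-x})\le e\,\mathbb E\exp\Big(-s\sum_kW_{kl}\Big)\le\exp\big(-cx^2/(\log x)^4\big)$$
for all large even $N$. The theorem follows from (6) and the portmanteau theorem. ∎
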